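\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defn}{Definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{remark}[defn]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\sO}{\mathcal O}
\newcommand{\sJ}{\mathcal J}
\newcommand{\sD}{\mathcal D}
\newcommand{\db}{\overline\partial}
\newcommand{\ddb}{i\partial\overline\partial}
\newcommand{\wt}{\widetilde}

\title[K\"ahler manifolds with almost nonnegative Ricci curvature]{Boundedness of rationally connected K\"ahler manifolds with almost nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

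\begin{document}

\begin{abstract}
Let $(X,\omega)$ be a rationally connected compact K\"ahler manifold of dimension $n$ with $\Ric(\omega)\cdot\diam^2\geq-\epsilon(n)\,\omega$. We prove that $X$ belongs to a bounded family up to isomorphism in codimension one, and that $-K_X$ is pseudoeffective. In particular $b_2(X)$ is bounded in terms of $n$. Nothing is assumed on the volume or on the K\"ahler class. The main analytic result is that, when the Todd genus is nonzero, a line bundle of small curvature on a manifold with such a metric is torsion. As an application, a rationally connected threefold with almost nonnegative Ricci curvature has nef anticanonical bundle.
\end{abstract}

\maketitle

\section{Introduction}

Compact K\"ahler manifolds with nef anticanonical bundles are now rather well understood. Their tangent bundles are generically semi-positive \cite{Cao13}. After a finite \'etale cover, they are fibre bundles over Ricci-flat manifolds with rationally connected fibres \cite{CH19,MWWZ}. The rationally connected ones are bounded up to isomorphism in codimension one \cite[Thm 1.6]{Bir23}.

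In terms of metrics, $-K_X$ is nef if and only if a fixed K\"ahler class contains, for every $\epsilon>0$, a metric with $\Ric(\omega)\geq-\epsilon\omega$ \cite{DPS93}. In Riemannian geometry, following Gromov, this inequality is normalized by the diameter instead.

\begin{defn}
A K\"ahler metric $\omega$ on a compact connected manifold $X$ has $\epsilon$-nonnegative Ricci curvature if
$$\Ric(\omega)\cdot\diam(X,\omega)^2\geq-\epsilon\,\omega .$$
We say that $X$ has almost nonnegative Ricci curvature if it carries such a K\"ahler metric for every $\epsilon>0$.
\end{defn}

When $\epsilon\to0$ and the diameter is $1$, the volume may tend to $0$ and the K\"ahler class may tend to infinity. So one cannot pass to the limit in cohomology. We nevertheless expect the following.

\begin{conj}\label{conj}
A compact K\"ahler manifold with almost nonnegative Ricci curvature has nef anticanonical bundle.
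\end{conj}

In this article we study the rationally connected case. We use only the condition
\begin{equation}\label{H}
H^0(X,\Omega_X^p\otimes T)=0\qquad\text{for all }p\geq1\text{ and all torsion line bundles }T .
\end{equation}
It holds if $H^0(X,(T_X^*)^{\otimes m})=0$ for all $m\geq1$, and in particular if $X$ is rationally connected. It also holds if $X$ is simply connected and $h^{p,0}(X)=0$ for all $p\geq1$. Our main result is

\begin{thm}\label{main}
For every $n$ there are constants $\epsilon(n)>0$ and $C(n)$ with the following property. Let $X$ be a compact K\"ahler manifold of dimension $n$ which satisfies \eqref{H} and carries a K\"ahler metric with $\epsilon(n)$-nonnegative Ricci curvature. Then

{\em (i):} $X$ is rationally connected.

{\em (ii):} $X$ is isomorphic in codimension one to a $\bQ$-factorial projective variety with a very ample divisor $A$ such that $A^n\leq C(n)$. Moreover $b_2(X)\leq C(n)$.

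{\em (iii):} $-K_X$ is pseudoeffective, and $0\leq c_1(X)^n\leq C(n)$.
\end{thm}

\begin{remark}
For positive Ricci curvature, $X$ is Fano and boundedness is due to Koll\'ar, Miyaoka and Mori \cite{KMM92}. For semi-positive Ricci curvature, (ii) is a case of Birkar's theorem quoted above. K\"ahler manifolds with almost nonnegative Ricci curvature were studied in \cite{Zha07,CGH}, and finiteness in the noncollapsed case is the subject of \cite{NC}. Theorem \ref{main} allows collapse. The K\"ahler condition is essential: the blow-up of $\mathbb P^2$ at any number of points has a Riemannian metric of positive Ricci curvature \cite{SY93}.
\end{remark}

\begin{remark}
Part (i) contains Mumford's criterion for rational connectedness in this setting. For nef anticanonical bundles the criterion is proved in \cite{Zha05,Cao13}. In general it follows from the nonvanishing theorem of the recent preprint \cite{OAI}, which we do not use.
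\end{remark}

Write $\{\omega\}$ for the class of $\omega/2\pi$. The metric enters the proof through the following statement, which can be viewed as a bound for a holomorphic version of Gromov's K-area \cite{Gro96}.

\begin{thm}\label{short}
For every $n$ there is $\epsilon_1>0$ with the following property. Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $\diam\leq1$, $\Ric(\omega)\geq-\epsilon_1\omega$ and $\chi(X,\sO_X)\neq0$. Let $L$ be a line bundle such that both classes $\epsilon_1\{\omega\}\pm c_1(L)$ are pseudoeffective. Then $L$ is torsion.
\end{thm}

As in \cite{BDS,Bir23}, we then decompose $X$ birationally into a tower of Fano type fibrations and apply Birkar's boundedness theorems. In our case there is no Calabi--Yau structure, and an error term appears at each level. Theorem \ref{short} shows that these errors are small.

As an application, we prove

\begin{thm}\label{three}
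Conjecture \ref{conj} holds for rationally connected threefolds.
\end{thm}

\begin{remark}
We do not prove Conjecture \ref{conj} in general. In dimension at least $4$ we obtain pseudoeffectivity of $-K_X$ but not nefness, and manifolds which do not satisfy \eqref{H} are not treated.
\end{remark}

\section{Preparatory lemmas}

We write $dV=\omega^n/\int_X\omega^n$, and all $L^p$ norms refer to $dV$. In this section and the next one, $C$ denotes constants depending only on $n$, unless stated otherwise. The following facts are classical. They follow from Gallot's Sobolev inequality, the resulting heat kernel bound and Kato's inequality (cf. \cite{Gal88,Ber88}).

\begin{lemme}\label{gallot}
Let $(X,\omega)$ be a compact K\"ahler manifold with $\diam\leq1$ and $\Ric(\omega)\geq-\omega$.

{\em (i):} There is $\kappa=\kappa(n)>1$ such that $\|w-\int w\,dV\|_{2\kappa}\leq C\|dw\|_2$ for all functions $w$.

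{\em (ii):} If $w$ is quasi-psh and $\Delta w\geq-a$, then $\sup w\leq\int w\,dV+Ca$.

{\em (iii):} Consider an operator $\nabla^*\nabla+R$ with $R\geq-1$ on a hermitian bundle of rank $r$ with a metric connection. It has at most $Cr$ eigenvalues $\leq1$, and the corresponding eigensections satisfy $\|u\|_\infty\leq C\|u\|_2$.
\end{lemme}

We also need the Skoda--Tian integrability estimate with uniform constants. The proof is a weighted version of the convexity of the K-energy along the approximate geodesics of Chen \cite{Che00}.

\begin{lemme}\label{skoda}
There are $\epsilon_0,c_0>0$ depending only on $n$ such that, if $\diam\leq1$ and $\Ric(\omega)\geq-\epsilon_0\omega$, then
$$\int_Xe^{-c_0(\psi-\sup\psi)}dV\leq C\qquad\text{for every $\omega$-psh function }\psi .$$
\end{lemme}

\begin{proof}
For a K\"ahler potential $\varphi$, let $\omega_\varphi=\omega+\ddb\varphi$ and $\mu_\varphi=\omega_\varphi^n/\int\omega^n$. Set
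$$E(\varphi)=\frac{\sum_{j=0}^n\int\varphi\,\omega_\varphi^j\wedge\omega^{n-j}}{(n+1)\int\omega^n},\quad
\sJ(\varphi)=E(\varphi)-\int\varphi\,d\mu_\varphi,\quad H(\varphi)=\int\log\frac{\omega_\varphi^n}{\omega^n}\,d\mu_\varphi .$$
Then $\sJ$ is Aubin's functional $I-J$, so $0\leq\sJ(\varphi)\leq n(\int\varphi\,dV-E(\varphi))$. We first prove
\begin{equation}\label{entropy}
\sJ(\varphi)\leq C_1(H(\varphi)+1),\qquad C_1=C_1(n).
\end{equation}

{\em Step 1: weighted convexity.} Normalize $E(\varphi)=0$. For $\eta>0$, let $(\varphi_t)_{0\leq t\leq1}$ be the smooth path of K\"ahler potentials from $0$ to $\varphi$ such that
$$c:=\dot u-|\partial u|^2=\eta e^{-f},\qquad\text{where }u=\dot\varphi_t,\quad f=\log(\omega_{\varphi_t}^n/\omega^n).$$
In this step, norms, traces and Laplacians refer to $\omega_{\varphi_t}$, and $\mu_t=\mu_{\varphi_t}$. By \cite{Che00} this path exists and converges in $C^1$ to the weak geodesic when $\eta\to0$. Moreover $\dot u$ and $f$ are bounded above independently of $\eta$. Hence $|\partial u|^2=O(1)$ and $\eta|f|\to0$ uniformly.

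Set $Dw=\dot w-\re\langle\partial w,\partial u\rangle$. Then $\frac d{dt}\int w\,d\mu_t=\int Dw\,d\mu_t$, $Du=c$ and $Df=\Delta u-\re\langle\partial f,\partial u\rangle$. Let $\sD u=(u_{jk})$ be the $(2,0)$-part of the Hessian of $u$, let $\nabla u=(u^j)$ be its $(1,0)$-gradient, and let $S$ be the scalar curvature. For a real function $w$ and a fixed closed real $(1,1)$-form $\theta$, the usual variation formulas read
$$\int w\,DS\,d\mu_t=-\re\int\langle\sD u,\sD w\rangle d\mu_t,\qquad
\int w\,D(\tr\theta)\,d\mu_t=\re\int\theta(\nabla u,\overline{\nabla w})\,d\mu_t,$$
$$D|\partial u|^2=2\re\langle\partial c,\partial u\rangle+\re(u_{jk}u^ju^k).$$

Let $g:\mathbb R\to[1,2]$ be smooth with $g',g''$ bounded, and let $G'=g$. Set
$$F(t)=\int g(u)f\,d\mu_t,\qquad Q(t)=\int\big(G(u)\Delta f-g'(u)|\partial u|^2\big)d\mu_t .$$
Integration by parts gives $F'=Q+\eta\int g'(u)f\,dV$. We now differentiate $Q$, using $\Delta f=\tr\Ric(\omega)-S$, $w=G(u)$ and $\partial c=-c\,\partial f$. The two terms $g'(u)\re(u_{jk}u^ju^k)$ cancel, and we get
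\begin{align*}
Q'={}&\int g(u)\big(|\sD u|^2+\Ric(\omega)(\nabla u,\overline{\nabla u})\big)d\mu_t\\
&+\eta\int\big(g(u)|\partial f|^2+g'(u)\re\langle\partial f,\partial u\rangle-g''(u)|\partial u|^2\big)dV .
\end{align*}
Since $g\geq1$, the second line is at least $-O(\eta)$. On the other hand, $\frac d{dt}\sJ(\varphi_t)=\int u(\tr\omega-n)d\mu_t$ vanishes at $t=0$, and its derivative is at least $\int\omega(\nabla u,\overline{\nabla u})d\mu_t-n\eta$. Thus $Q+2\epsilon_0\frac d{dt}\sJ(\varphi_t)$ is nondecreasing up to $O(\eta)$. We have $f=0$ at $t=0$, and $F(1)\leq2H(\varphi)+1$. Integrating over $[0,1]$, we obtain for small $\eta$
\begin{equation}\label{weighted}
-\int g'(u_0)|\partial u_0|^2dV=Q(0)\leq B:=2H(\varphi)+2\epsilon_0\sJ(\varphi)+2,
\end{equation}
where $u_0=u|_{t=0}$. The errors depend on $g$ only through the bounds for $g'$ and $g''$.

{\em Step 2: proof of \eqref{entropy}.} Let $m$ be a median of $u_0$, and let $b=1-1/(2\kappa)>1/2$. Let $g_0$ decrease from $2$ to $1$, with derivative proportional to $(1+x^2)^{-b}$. Take $g(s)=g_0((s-m)/B)$, and set
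$$w=\int_0^{(u_0-m)/B}(1+x^2)^{-b/2}dx .$$
Then \eqref{weighted} says that $\|dw\|_2\leq C$. As $w$ has median $0$, Lemma \ref{gallot} (i) gives $\|w\|_{2\kappa}\leq C$. Since $2\kappa(1-b)=1$, it follows that $\|u_0-m\|_1\leq CB$.

We have $\frac{d^2}{dt^2}E(\varphi_t)=\eta$, so $\int u_0\,dV=-\eta/2$. Therefore $\|u_0\|_1\leq CB$. By \cite[Thms 1 and 3]{Dar15}, the limit of $\|u_0\|_1$ as $\eta\to0$ is the distance $d_1(0,\varphi)$, and $\|\varphi\|_1\leq Cd_1(0,\varphi)$ with a dimensional constant. Hence $\sJ(\varphi)\leq n\|\varphi\|_1\leq CB$. This gives \eqref{entropy} if $\epsilon_0$ is small.

{\em Step 3: duality.} Let $a=1/C_1$, let $\psi$ be a K\"ahler potential, and set $Z=\int e^{-a\psi}dV$. By Yau's theorem, $\mu_\varphi=e^{-a\psi}dV/Z$ for some $\varphi$. Concavity of $E$ gives $-\int\psi\,d\mu_\varphi\leq\sJ(\varphi)-E(\psi)$. Therefore
$$\log Z=-a\int\psi\,d\mu_\varphi-H(\varphi)\leq1-aE(\psi).$$
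By decreasing approximation, this holds for all bounded $\omega$-psh functions. Now let $\psi$ be any $\omega$-psh function with $\sup\psi=0$. Lemma \ref{gallot} (ii) gives $-E(\max(\psi,-t))\leq(nt+C)/(n+1)$. So the set $\{\psi\leq-t\}$ has measure at most $Ce^{-at/(n+1)}$, and we can take $c_0=a/(2n+2)$.
\end{proof}

We now recall some birational geometry. All boundaries have rational coefficients. We write $a(v,Y,B)$ for the log discrepancy of a divisorial valuation $v$. It is homogeneous in $v$, and we set it equal to $0$ for the trivial valuation. A pair is $\gamma$-lc if $a(\ord_E,Y,B)\geq\gamma$ for all prime divisors $E$ over $Y$.

Let $(Y,B)$ be a projective klt pair and $f:Y\to Z$ a contraction with $K_Y+B\sim_\bQ f^*L$. On each birational model $\pi:\wt Z\to Z$, the canonical bundle formula gives $\pi^*L\sim_\bQ K_{\wt Z}+B_{\wt Z}+M_{\wt Z}$. The coefficient of a prime divisor $E$ in the discriminant $B_{\wt Z}$ is
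$$1-\inf\{a(v,Y,B)\ |\ v|_{\bC(Z)}=\ord_E\}.$$
On a sufficiently high model, $M_{\wt Z}$ is nef and compatible with further pull-backs \cite[Thm 0.2]{Amb04}.

\begin{thm}[{\cite[Thm 1.1]{Bir23}}]\label{birbase}
If $(Y,B)$ is $\gamma$-lc and $-K_Y$ is big over $Z$, then the coefficients of all the $B_{\wt Z}$ are at most $1-\gamma'$, where $\gamma'>0$ depends only on $\gamma$ and $\dim Y$.
\end{thm}

We call $(Y,B)\to Z$ a $(d,r,\gamma)$-fibration if $(Y,B)$ is $\gamma$-lc of dimension $d$, $-K_Y$ is big over $Z$, and $Z$ has a very ample divisor $A_Z$ such that $A_Z^{\dim Z}\leq r$ and $A_Z-L$ is ample. The morphism $f$ may be constant or birational, and in particular it may be the identity.

\begin{thm}[{\cite[Thms 1.2--1.4]{Bir22}}]\label{birfib}
Consider the $(d,r,\gamma)$-fibrations for fixed $d,r,\gamma$.

{\em (i):} The pairs $(Y,G)$, with $G$ reduced and $\frac12G\leq B$, form a bounded family.

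{\em (ii):} There is $t=t(d,r,\gamma)>0$ such that $(Y,B+tP)$ is klt for every effective $\bQ$-Cartier divisor $P$ with $f^*A_Z+B-P$ pseudoeffective.
\end{thm}

\begin{lemme}\label{polar}
Let $(Y,B)\to Z$ be a $(d,r,\gamma)$-fibration with $Y$ $\bQ$-factorial and $\frac12A_Z\pm L$ ample. Then $Y$ has a very ample divisor $A$, with $A^d$ bounded in terms of $d,r,\gamma$, such that $A-f^*A_Z$, $A\pm K_Y$ and $A\pm B$ are ample.
\end{lemme}

\begin{proof}
Apply Theorem \ref{birfib} (i) to $B+\frac12f^*G$, with $G\in|A_Z|$ general. We get a very ample $A_0$ such that $A_0^d$ and $A_0^{d-1}\cdot f^*A_Z$ are bounded. By the Khovanskii--Teissier inequalities, the very ample divisor $A_1=A_0+f^*A_Z$ has bounded degree. The pairs $(Y,0)$ and $(Y,(1+t)B)$ are klt. So $K_Y+3dA_1$ and $f^*L+tB+3dA_1$ are ample, by the bound on the length of extremal rays. As $A_1\pm f^*L$ are ample and $B\sim_\bQ f^*L-K_Y$, a bounded multiple of $A_1$ has the required properties.
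\end{proof}

\section{Line bundles of small curvature}

\begin{proof}[Proof of Theorem \ref{short}]
Suppose that there is a sequence of counterexamples $(X,\omega,L)$ with $\epsilon_1$ replaced by $\epsilon\to0$. We omit the index and pass freely to subsequences.

Consider hermitian bundles of bounded rank with metric connections. We call a sequence of smooth sections {\em almost parallel} if
$$\|u\|_\infty=O(1),\qquad\|u\|_2\to1,\qquad\|\nabla u\|_2\to0 .$$
By the Kato and Poincar\'e inequalities, we then have $|u|\to1$ in $L^2$. By Lemma \ref{gallot} (iii) applied to $\nabla^*\nabla$, an almost parallel section exists as soon as some $u\neq0$ satisfies $\|\nabla u\|_2=o(\|u\|_2)$.

\smallskip
{\em Step 1: there is no almost parallel $(0,1)$-form.} (Compare the vanishing of the Todd genus in \cite{CGH}.) Let $\mathsf D=\db+\db^*$ act on $\Lambda^{0,\bullet}$. The curvature term in the Weitzenb\"ock formula for $2\mathsf D^2$ involves only the Ricci curvature, so it is at least $-C\epsilon$. By Lemma \ref{gallot} (iii), we may assume that a fixed number of eigenvalues of $\mathsf D^2$ tend to $0$, and that the others stay bounded away from $0$. Let $V=V^{\rm even}\oplus V^{\rm odd}$ be spanned by the eigenforms of the first kind. Then
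$$\chi(X,\sO_X)=\dim V^{\rm even}-\dim V^{\rm odd},$$
and every sequence of unit vectors $u\in V$ is almost parallel.

Suppose that $\xi$ is an almost parallel $(0,1)$-form. The Clifford product $\xi\cdot u$ has pointwise norm $|\xi||u|$, so it is almost parallel. In particular $\|\mathsf D(\xi\cdot u)\|_2\to0$, and the orthogonal projection of $\xi\cdot u$ to $V$ is nonzero. This gives an injective endomorphism of $V$ which reverses the parity. Hence $\chi(X,\sO_X)=0$, a contradiction.

\smallskip
{\em Step 2: two metrics.} Fix a Hermitian--Einstein metric on $L$. Let $M=L^k$ with $|k|\leq k_0:=2^n+n+1$, and let $h$ be the induced metric. Norms and connections refer to $h$ unless stated otherwise. Set $\delta=2k_0\epsilon$. Then $|\tr_\omega i\Theta_h|\leq n\delta$, and there are quasi-psh functions $\varphi_\pm$ such that
$$\pm i\Theta_h+\ddb\varphi_\pm\geq-\delta\omega,\qquad\sup\varphi_\pm=0 .$$
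By \cite{Dem92}, we may assume that $\varphi_+$ is smooth outside an analytic set, along which it tends to $-\infty$.

As $\Delta\varphi_\pm\geq-2n\delta$, we have $\int\varphi_\pm dV\geq-C\delta$. The function $\varphi_++\varphi_-$ is $2\delta\omega$-psh, it is at most $\varphi_+$, and its supremum is at least $-C\delta$. So Lemma \ref{skoda} gives $\|e^{-\varphi_+}\|_p=O(1)$ for every fixed $p$.

Let $\varphi$ be a regularized maximum of $\varphi_+$ and $-T$, for a large constant $T$. It is smooth and $\varphi_+\leq\varphi\leq0$. The metric $h_+=he^{-\varphi}$ satisfies
$$i\Theta_{h_+}\geq-(\delta+b)\omega,\qquad b=\sup_X|\Theta_h|\cdot\mathbf 1_{\{\varphi_+<1-T\}} .$$
Let $p=\kappa/(\kappa-1)$. For each term of the sequence, we choose $T$ so large that $\|b\|_{2p}\leq\delta$. Then
\begin{equation}\label{weights}
\|e^{-\varphi}\|_p=O(1),\qquad\|(\delta+b)e^{-\varphi}\|_p\to0 .
\end{equation}

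\smallskip
{\em Step 3: if the $\db$-Laplacian on $\Lambda^{n,q}\otimes(M,h_+)$ has an eigenvalue $\lambda\to0$, then $\Lambda^{n-q,0}\otimes(M,h)$ has an almost parallel section.} We argue as in the hard Lefschetz theorem of \cite{DPS01}. Write an eigenform as $\omega^q\wedge v$, where $v$ is an $M$-valued $(n-q,0)$-form. The Bochner--Kodaira--Nakano identity, H\"older's inequality and \eqref{weights} give
$$\|\db v\|_2^2\leq\int|\db v|^2e^{-\varphi}dV\leq\int\big(\lambda+n(\delta+b)\big)|v|^2e^{-\varphi}dV=o(1)\|v\|_{2\kappa}^2 .$$
As in \cite{Eno88,Cao13}, we now use that the mean curvature of $T_X$ is the Ricci tensor. It follows that the mean curvature of $\Omega_X^{n-q}\otimes(M,h)$ is at most $n(\epsilon+\delta)$. By the Bochner formula for this bundle and the Sobolev inequality,
$$\|\nabla v\|_2^2\leq C\|\db v\|_2^2+o(1)\|v\|_2^2\leq o(1)\big(\|v\|_2^2+\|\nabla v\|_2^2\big).$$
Hence $\|\nabla v\|_2=o(\|v\|_2)$.

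\smallskip
{\em Step 4: a nonzero power of $L$ has an almost parallel section.} The polynomial $k\mapsto\chi(X,K_X\otimes L^k)$ has degree at most $n$ and does not vanish at $0$. So $K_X\otimes L^k$ has nonzero cohomology for $2^n+1$ values of $k$ in $[1,k_0]$. For these $k$, Step 3 gives almost parallel sections $v_k$ of $\Lambda^{\bullet,0}\otimes L^k$.

The bundle $\Lambda^{\bullet,0}$ has rank $2^n$. Thus the Gram determinant of the $v_k$, computed in a unit frame of $L$, vanishes everywhere. Its entries are bounded, and its diagonal entries tend to $1$ in $L^2$. So for some $k\neq l$, the section $\langle v_k,v_l\rangle$ of $L^{k-l}$ does not tend to $0$ in $L^2$. Its covariant derivative tends to $0$ in $L^2$. Hence $M=L^{k-l}$ has an almost parallel section, and by conjugation $M^{-1}$ has one too. We call the latter $s$.

\smallskip
{\em Step 5: $M$ is trivial.} Equip $M^{-1}$ with $h_+^{-1}=h^{-1}e^{\varphi}$. We have $\int|\db s|^2e^\varphi dV\to0$, whereas
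$$\int|s|^2e^\varphi dV\geq\|s\|_1^2/\|e^{-\varphi}\|_1$$
stays bounded away from $0$. So the lowest eigenvalue $\lambda$ of $\db^*\db$ on sections of $M^{-1}$ tends to $0$. By Serre duality, $\lambda$ is an eigenvalue on $\Lambda^{n,n}\otimes(M,h_+)$.

If $\lambda>0$, applying $\db^*$ shows that it is also an eigenvalue on $\Lambda^{n,n-1}\otimes(M,h_+)$. Step 3 then gives an almost parallel section of $\Lambda^{1,0}\otimes M$. Its product with $s$ is an almost parallel $(1,0)$-form, and the conjugate of this form contradicts Step 1.

Therefore $\lambda=0$, and $M^{-1}$ has a nonzero holomorphic section $\sigma$. By the Poincar\'e--Lelong formula, $\psi=\varphi_++\log|\sigma|^2$ is $\delta\omega$-psh. If $\sigma$ had a zero, $e^{-\psi}$ would not be integrable, which contradicts Lemma \ref{skoda} once $\delta\leq c_0$. So $M$ is trivial and $L$ is torsion, contrary to the choice of the sequence.
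\end{proof}

\section{Main theorem}

Consider a sequence of K\"ahler $n$-folds $(X,\omega)$ satisfying \eqref{H}, with $\diam=1$, $\Ric(\omega)\geq-\epsilon\omega$ and $\epsilon\to0$. To prove Theorem \ref{main}, it suffices to show that some subsequence satisfies (i)--(iii) with a constant independent of the index. We again omit the index and pass freely to subsequences. A {\em fixed} constant is one independent of the index.

By \eqref{H}, $X$ is projective, $\chi(X,\sO_X)=1$, and $H^2(X,\mathbb R)$ is spanned by divisors. Choose a $\bQ$-divisor $\alpha$ such that $\alpha-\epsilon\{\omega\}$ and $2\epsilon\{\omega\}-\alpha$ are ample. Then
$$\alpha\quad\text{and}\quad\beta:=\alpha-K_X\quad\text{are ample.}$$
Set $N=\epsilon_1/(2\epsilon)$, so that $N\to\infty$. For an integral divisor $L$, Theorem \ref{short} gives
\begin{equation}\label{sparse}
N\alpha+L\text{ and }N\alpha-L\text{ pseudoeffective}\quad\Longrightarrow\quad L\text{ is torsion.}
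\end{equation}
We make no further use of the metric.

Let $g:X\dashrightarrow Y$ be a dominant rational map to a normal projective variety. It is defined in codimension one, so $\bQ$-Cartier divisors can be pulled back, and $g^*$ preserves pseudoeffectivity. For a prime divisor $T\subset X$, the restriction of $\ord_T$ to $\bC(Y)$ is either trivial or a positive integral multiple of $\ord_E$, for a prime divisor $E$ over $Y$. We call the divisors $E$ obtained in this way {\em marked}. Only finitely many marked divisors are exceptional over $Y$. We write $\sigma_E(D)$ for the coefficient of $E$ in the negative part of the divisorial Zariski decomposition of a pseudoeffective divisor $D$ \cite[Ch. III]{Nak04}.

\begin{defn}
A sequence of pairs $(Y,\Delta)$ with dominant rational maps $g:X\dashrightarrow Y$ is admissible if the following hold, where $D=K_Y+\Delta$ and $\gamma>0$ is fixed.

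{\em (a):} $Y$ is smooth and projective, $(Y,\Delta)$ is $\gamma$-lc, $\Delta$ is big, and $D$ is pseudoeffective.

{\em (b):} Every marked divisor is a divisor on $Y$, and $\alpha-g^*D$ is pseudoeffective.

{\em (c):} $\sigma_E(D)\geq\gamma$ for every unmarked prime divisor $E\subset Y$.
\end{defn}

For an admissible sequence and a marked divisor $F\subset Y$, we have
\begin{equation}\label{smallcoef}
D-aF\text{ pseudoeffective}\quad\Longrightarrow\quad a<1/N .
\end{equation}
Otherwise \eqref{sparse} would apply to the nonzero effective divisor $g^*F$.

\begin{prop}\label{tower}
Let $(Y,\Delta)$ be an admissible sequence of dimension $d$. After passing to a subsequence, there are birational contractions $Y\dashrightarrow Y^\flat$ onto $\bQ$-factorial projective varieties, and very ample divisors $A$ on $Y^\flat$, with the following properties. Here $\flat$ denotes push-forward.

{\em (i):} $Y^\flat$ is rationally connected, and all its prime divisors are marked.

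{\em (ii):} $A^d=O(1)$, and $(Y^\flat,\Delta^\flat)$ is $\gamma^\flat$-lc for a fixed $\gamma^\flat>0$.

{\em (iii):} $A\pm\Delta^\flat$ and $\delta A\pm D^\flat$ are ample, where $\delta\to0$.
\end{prop}

\begin{proof}
We use induction on $d$. The case $d=0$ is trivial, so let $d>0$.

\smallskip
{\em Step 1: the pseudoeffective threshold tends to $1$.} Let $\tau\in[0,1]$ be the smallest number such that $K_Y+\tau\Delta$ is pseudoeffective. Suppose that $1-\tau\geq1/N$. Since $D-(1-\tau)\Delta$ is pseudoeffective, so is $ND-\Delta$. As $K_Y=D-\Delta$, both $ND\pm K_Y$ are then pseudoeffective. By (b) and \eqref{sparse}, the integral divisor $g^*K_Y$ is torsion. But pull-back of $d$-forms gives a nonzero map $\sO_X(g^*K_Y)\to\Omega_X^d$, which contradicts \eqref{H}. Therefore
\begin{equation}\label{tau}
1-\tau<1/N .
\end{equation}

\smallskip
{\em Step 2: a Fano type fibration.} As $\tau>0$ and $\Delta$ is big, \cite{BCHM} shows that $\tau$ is rational and that $(Y,\tau\Delta)$ has a $\bQ$-factorial good minimal model $(Y',\tau\Delta')$. Let $f:Y'\to Z$ be the contraction to its ample model, so that
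$$K_{Y'}+\tau\Delta'\sim_\bQ f^*D_Z\qquad\text{with $D_Z$ ample.}$$
The divisor $K_Y+\tau\Delta$ is not big, so $\dim Z<d$. Let $\psi:Y\dashrightarrow Z$ be the induced map. For a prime divisor $F\subset Y$, set $\sigma_F=\sigma_F(K_Y+\tau\Delta)$. Then
\begin{equation}\label{zariski}
K_Y+\tau\Delta\sim_\bQ\psi^*D_Z+\sum\sigma_FF ,
\end{equation}
and $F$ is contracted on $Y'$ if and only if $\sigma_F>0$.

If $F$ is marked, then $\sigma_F<1/N$ by \eqref{smallcoef}. If $F$ is unmarked, then $\sigma_F\geq\gamma-(1-\tau)>0$ by (c) and \eqref{tau}. Hence all prime divisors on $Y'$, and therefore on $Z$, are marked. If $Z$ is a point, we put $\Theta=\tau\Delta$, $s=0$, $Z^\flat=Z$, and go to Step 5, where all divisors coming from the base are then zero.

\smallskip
{\em Step 3: an admissible pair on the base.} Since $\Delta$ is big, there are an effective ample $\bQ$-divisor $H_0$ on $Z$ and a $\bQ$-divisor $G\sim_\bQ\Delta$ with $G\geq\psi^*H_0$. We take $H_0$ general, so that $\ord_E(H_0)=0$ for every marked $E$ which is exceptional over $Z$. Set
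$$\Theta=\tau\big((1-s)\Delta+sG\big),\qquad H=s\tau H_0 ,$$
and let $\Theta'$ be the push-forward of $\Theta$ to $Y'$. We choose a rational $s\in(0,1/N)$ so small that $(Y,\Theta)$ is $\gamma/2$-lc and $(Y',\Theta'+f^*H)$ is klt. As $\Theta\sim_\bQ\tau\Delta$, the pair $(Y',\Theta')$ is a minimal model of $(Y,\Theta)$. So it is $\gamma/2$-lc, and for $F\subset Y$ we have
\begin{equation}\label{discF}
a(\ord_F,Y',\Theta')=1-\ord_F(\Theta)+\sigma_F .
\end{equation}

Apply the canonical bundle formula to $(Y',\Theta')\to Z$, on a high resolution $\pi:\wt Z\to Z$ which contains all marked divisors. We have $B_Z\geq H$, because $\Theta'\geq f^*H$. The divisor $M_{\wt Z}+\frac12\pi^*H$ is nef and big. By Theorem \ref{birbase}, it is $\bQ$-linearly equivalent to an effective $M'$ such that, for
$$\Gamma=B_{\wt Z}-\tfrac12\pi^*H+M',$$
all log discrepancies of $(\wt Z,\Gamma)$ are at least a fixed $\gamma_1>0$. We replace $\wt Z$ by a log resolution, and $\Gamma$ by its crepant pull-back. Then $K_{\wt Z}+\Gamma\sim_\bQ\pi^*D_Z$ and $\pi_*\Gamma\geq\frac12H$. If $v$ is a divisorial valuation of $Y'$ with restriction $w$ to $\bC(Z)$, then
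\begin{equation}\label{compare}
a(w,\wt Z,\Gamma)\leq a(v,Y',\Theta')+\tfrac12w(H)\leq2a(v,Y',\Theta').
\end{equation}
The first inequality comes from the definition of the discriminant. The second holds because $(Y',\Theta'+f^*H)$ is klt.

For a marked divisor $E\subset\wt Z$, set
$$n_E=\min_F\ \sigma_F/m_F ,$$
where $F$ runs over the marked divisors of $Y$ with $\ord_F|_{\bC(Z)}=m_F\ord_E$ and $m_F\geq1$. Then $0\leq n_E<1/N$, and $n_E=0$ unless $E$ is $\pi$-exceptional. An unmarked divisor $E\subset\wt Z$ is $\pi$-exceptional, and for it we set $n_E=1-\gamma_1/2-\ord_E(\Gamma)\geq\gamma_1/2$. Define
$$\wt\Delta=\Gamma+\sum n_EE,\qquad\wt D=K_{\wt Z}+\wt\Delta\sim_\bQ\pi^*D_Z+\sum n_EE .$$

We check that $(\wt Z,\wt\Delta)$ is admissible. Let $E$ be marked and exceptional, and let $F$ realize the minimum defining $n_E$. Since $\ord_E(H)=0$, \eqref{discF} and \eqref{compare} give
$$\ord_E(\Gamma)\geq1-(1+\sigma_F)/m_F\geq-n_E .$$
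So $\wt\Delta$ is effective. Its support contains that of $\pi^*H$, so it is big. It has simple normal crossings, and its coefficients are at most $1-\gamma_1/2$ for $N$ large. This proves (a). Condition (c) holds because $\sum n_EE$ is effective and exceptional.

For (b), recall that every prime divisor of $X$ either dominates $Y$ or maps onto a marked divisor of $Y$. By the definition of $n_E$, the pull-back of $\sum n_EE$ to $X$ is thus at most $g^*(\sum\sigma_FF)$, and the pull-back of $D_Z$ is $g^*\psi^*D_Z$. So (b) follows from \eqref{zariski} and from (b) for $(Y,\Delta)$.

By induction, we obtain a contraction $\wt Z\dashrightarrow Z^\flat$, a very ample divisor $A_Z$ on $Z^\flat$, and numbers $\delta_Z\to0$ which satisfy (i)--(iii).

\smallskip
{\em Step 4: changing the base costs little.} On a common resolution of $\wt Z$ and $Z^\flat$, let $\Xi$ be the pull-back of $K_{Z^\flat}+\wt\Delta^\flat$ minus the pull-back of $K_{\wt Z}+\Gamma$. Thus
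$$w(\Xi)=a(w,\wt Z,\Gamma)-a(w,Z^\flat,\wt\Delta^\flat),$$
and $\ord_E(\Xi)=n_E$ for every prime divisor $E\subset Z^\flat$. Since $K_{\wt Z}+\Gamma$ is nef, the negativity lemma gives $\Xi\geq0$.

Choose $D_Z$ effective. The sum of $\Xi$ and the pull-back of $D_Z$ is then the pull-back of an effective divisor $P\sim_\bQ\wt D^\flat$ on $Z^\flat$. Apply Theorem \ref{birfib} (ii) to the identity of $(Z^\flat,\wt\Delta^\flat)$ and to $P/\delta_Z$. For a fixed $t>0$, we get
$$w(\Xi)\leq w(P)\leq\frac{\delta_Z}t\,a(w,Z^\flat,\wt\Delta^\flat)\leq\frac{\delta_Z}t\,a(w,\wt Z,\Gamma).$$
By \eqref{compare}, we may therefore assume that for all divisorial valuations $v$ of $Y'$,
\begin{equation}\label{xi}
v(\Xi)\leq\tfrac12\,a(v,Y',\Theta').
\end{equation}

\smallskip
{\em Step 5: a model over $Z^\flat$.} Let $W$ be a sufficiently high log resolution of $Y$ and $Y'$ which maps to the model carrying $\Xi$. Let $K_W+\Theta^\sharp$ be the sum of the pull-backs of $K_{Y'}+\Theta'$ and of $\Xi$. It is $\bQ$-linearly equivalent to the pull-back of $\wt D^\flat$. By \eqref{xi}, the coefficients of $\Theta^\sharp$ are at most $1-\gamma/4$.

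Call a prime divisor $F\subset W$ {\em kept} if it is a marked divisor of $Y$ and one of the following holds:
\begin{itemize}
\item $F$ dominates $Z^\flat$ and $\sigma_F=0$;
\item $F$ maps onto a divisor $E\subset Z^\flat$ and $\sigma_F=m_Fn_E$.
\end{itemize}
All but finitely many prime divisors are kept. By \eqref{discF}, a kept divisor has the same coefficient in $\Theta^\sharp$ as in $\Theta$. Every prime divisor of $Z^\flat$ is marked, so it is the image of a kept divisor.

Let $\Theta_W$ agree with $\Theta$ along the kept divisors and have coefficient $1-\gamma/8$ along all others. We may assume that it has simple normal crossings. It is big, and
$$K_W+\Theta_W\sim_{\bQ,Z^\flat}R:=\Theta_W-\Theta^\sharp\geq0 .$$
The components of $R$ are exactly the divisors which are not kept. By \cite{BCHM}, a $(K_W+\Theta_W)$-MMP over $Z^\flat$ ends with a $\bQ$-factorial model $h:Y^\flat\to Z^\flat$ on which $R^\flat$ is relatively semiample. It contracts only components of $R$.

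The horizontal components of $R$ are exceptional over $Y'$. So $R$ has Iitaka dimension zero on a general fibre, and $R^\flat$ is vertical. Over each prime divisor of $Z^\flat$ there is a prime divisor of $Y^\flat$ which is not a component of $R^\flat$. Thus $R^\flat$ is very exceptional and relatively nef, and $R^\flat=0$ by \cite[Lemma 3.3]{Bir12}.

Hence the prime divisors of $Y^\flat$ are exactly the kept ones. In particular they are marked, and $Y\dashrightarrow Y^\flat$ is a birational contraction. The pair $(Y^\flat,\Theta^\flat)$ is $\gamma/8$-lc, $\Theta^\flat$ is big, and
$$K_{Y^\flat}+\Theta^\flat\sim_\bQ h^*\wt D^\flat .$$
So $h$ is a $(d,r,\gamma/8)$-fibration with $r$ fixed. Its general fibre is of Fano type, hence rationally connected \cite{Zha06}. By \cite{GHS}, $Y^\flat$ is rationally connected. This proves (i).

\smallskip
{\em Step 6: the bounds.} Lemma \ref{polar} gives a very ample $A$ of bounded degree such that $A-h^*A_Z$ and $A\pm\Theta^\flat$ are ample. We have
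$$\Delta^\flat\sim_\bQ\tau^{-1}\Theta^\flat,\qquad D^\flat\sim_\bQ h^*\wt D^\flat+(\tau^{-1}-1)\Theta^\flat .$$
After doubling $A$, (iii) follows from \eqref{tau} and $\delta_Z\to0$. By Theorem \ref{birfib} (ii), $(Y^\flat,\Theta^\flat+t\Delta^\flat)$ is klt for a fixed $t>0$. Finally $\Delta^\flat\leq\Theta^\flat+(1-\tau+s)\Delta^\flat$, and $1-\tau+s\leq t/2$ for $N$ large. So $(Y^\flat,\Delta^\flat)$ is $\gamma/16$-lc, which proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Delta\sim_\bQ\beta$ be a smooth divisor with coefficient at most $1/2$. Then $K_X+\Delta\sim_\bQ\alpha$, and $(X,\Delta)$ is admissible for the identity map. Proposition \ref{tower} gives $X\dashrightarrow X^\flat$ with a very ample divisor $A^\flat$. In particular (i) holds.

\smallskip
{\em Boundedness.} As $K_X+\Delta$ is nef, the negativity lemma shows that every divisor of $X$ contracted on $X^\flat$ has log discrepancy at most $1$ for $(X^\flat,\Delta^\flat)$. By \cite[Cor. 1.4.3]{BCHM}, there is a birational morphism $\mu:X^\natural\to X^\flat$, with $X^\natural$ projective and $\bQ$-factorial, which extracts exactly these divisors. Then $X\dashrightarrow X^\natural$ is an isomorphism in codimension one.

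With the crepant boundary, $\mu$ is an $(n,r,\gamma^\flat)$-fibration. By Lemma \ref{polar}, $X^\natural$ has a very ample divisor $A$ of bounded degree such that $A-\mu^*A^\flat$ and $A+K_{X^\natural}$ are ample. Projective varieties of bounded dimension and degree have bounded Betti numbers. So $b_2(X)=\rho(X)=\rho(X^\natural)$ is bounded, and (ii) is proved.

\smallskip
{\em The Chern number.} Pull back $\alpha$, $\beta$ and $A$ to a common resolution of $X$ and $X^\natural$, where all three are nef. By the negativity lemma, $\alpha$ and $\beta$ are at most the pull-backs of their push-forwards to $X^\flat$. So Proposition \ref{tower} (iii) shows that
\begin{equation}\label{dominate}
\delta A-\alpha\quad\text{and}\quad A-\beta\quad\text{are pseudoeffective,}\qquad\delta\to0 .
\end{equation}
Hence $0\leq\beta^n\leq A^n$, and
\begin{equation}\label{numbers}
\alpha^j\cdot\beta^k\cdot A^{n-j-k}\leq\delta^jA^n\to0\qquad\text{for }j\geq1 .
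\end{equation}
Thus $c_1(X)^n=(\beta-\alpha)^n=\beta^n+o(1)$. This integer is therefore bounded, and eventually nonnegative.

\smallskip
{\em Pseudoeffectivity.} By \eqref{dominate}, $-K_{X^\natural}+\delta A$ is pseudoeffective. After passing to a subsequence, we may assume that the $(X^\natural,A)$ are fibres of a polarized family over an irreducible base $T$, at points which eventually avoid each proper closed subset. Shrinking $T$, we obtain a smooth projective family $\mathcal W\to T$ of resolutions $p:W\to X^\natural$, with reduced exceptional divisor $\mathcal E$.

Write $K_W=p^*K_{X^\natural}+\sum k_jE_j$. Then $k_j>-1$, and $p^*A+K_W-\sum k_jE_j$ is nef. Taking degrees with respect to a relatively ample divisor on $\mathcal W$, we see that all $k_j$ are at most a fixed integer $m$. Set $\Lambda=-K_{\mathcal W/T}+m\mathcal E$. Then $\Lambda+\delta p^*A$ is pseudoeffective on the fibres $W$ of our sequence.

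Suppose that $\Lambda$ is not pseudoeffective on the geometric generic fibre. By \cite{BDPP}, it is negative on a covering family of curves. This family specializes to a covering family on every fibre over a dense open subset of $T$, with constant intersection numbers. That is impossible, since $\delta\to0$. So $\Lambda$ is pseudoeffective on the geometric generic fibre, and on every fibre by semicontinuity. Pushing forward, we see that $-K_{X^\natural}$ is pseudoeffective. So is $-K_X$, and (iii) is proved.
\end{proof}

\section{Application to threefolds}

\begin{proof}[Proof of Theorem \ref{three}]
We apply the previous section to a sequence of metrics on the fixed threefold $X$. Then $L=-K_X=\beta-\alpha$ is pseudoeffective, and \eqref{numbers} holds. Suppose that $L\cdot C<0$ for some curve $C$. Since $\beta$ is nef, we have $\alpha\cdot C\geq1$. Let $L=P+\sum s_jE_j$ be the divisorial Zariski decomposition. There are two cases.

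\smallskip
{\em Case 1: $P\cdot C<0$.} Then $C$ lies in the non-nef locus of $P$. Fix an ample divisor $H$. There is $\nu>0$ such that, for all small $t>0$, every effective $\mathbb R$-divisor in the class $P+tH$ has multiplicity at least $\nu$ along $C$ \cite[Ch. III]{Nak04}. As $P$ is movable, this class contains two effective divisors without common component. Intersecting them and letting $t\to0$, we get
$$\alpha\cdot P^2\geq\nu^2\,\alpha\cdot C\geq\nu^2 .$$
On the other hand, $\beta-P$ is pseudoeffective, and $P$ is pseudoeffective on every surface. So
$$\alpha\cdot P^2\leq\alpha\cdot P\cdot\beta\leq\alpha\cdot\beta^2\to0 ,$$
a contradiction.

\smallskip
{\em Case 2: $P\cdot C\geq0$.} Then $C$ lies in some $E=E_j$. Let $\wt E$ be the strict transform of $E$ on the common resolution of $X$ and $X^\natural$, which we choose so that $\wt E$ is smooth. Since $\beta-s_jE$ is pseudoeffective, \eqref{numbers} gives
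$$\alpha\cdot\beta\cdot\wt E\to0,\qquad\alpha\cdot A\cdot\wt E\to0 .$$
The integers $L^2\cdot\wt E\geq-2\alpha\cdot\beta\cdot\wt E$ and $L\cdot A\cdot\wt E\geq-\alpha\cdot A\cdot\wt E$ are therefore eventually nonnegative. The divisor $E$ is not contracted on $X^\natural$, so $A|_{\wt E}$ is nef and big. By the Hodge index theorem, $L|_{\wt E}$ is pseudoeffective.

Fix a resolution $S\to E$. Then $L|_S$ is pseudoeffective but not nef. So there are a curve $C'\subset S$ and a number $s'>0$ such that $L\cdot C'<0$ and $L|_S-s'C'$ is pseudoeffective. We obtain
$$s'\leq s'\,\alpha\cdot C'\leq\alpha\cdot L\cdot E\leq\alpha\cdot\beta\cdot E\to0 ,$$
again a contradiction. Hence $-K_X$ is nef.
\end{proof}

\begin{thebibliography}{MWWZ}

\bibitem[Amb04]{Amb04} F. Ambro, {\em Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem[B\'er88]{Ber88} P. B\'erard, {\em From vanishing theorems to estimating theorems: the Bochner technique revisited}, Bull. Amer. Math. Soc. 19 (1988).

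\bibitem[Bir12]{Bir12} C. Birkar, {\em Existence of log canonical flips and a special LMMP}, Publ. Math. IH\'ES 115 (2012).

\bibitem[Bir22]{Bir22} C. Birkar, {\em Boundedness of Fano type fibrations}, arXiv:2209.08797.

\bibitem[Bir23]{Bir23} C. Birkar, {\em Singularities on Fano fibrations and beyond}, arXiv:2305.18770.

\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[BDS]{BDS} C. Birkar, G. Di Cerbo, R. Svaldi, {\em Boundedness of elliptic Calabi--Yau varieties with a rational section}, J. Differential Geom. 128 (2024).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, Th. Peternell, {\em The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Cao13]{Cao13} J. Cao, {\em A remark on compact K\"ahler manifolds with nef anticanonical bundles and its applications}, arXiv:1305.4397.

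\bibitem[CH19]{CH19} J. Cao, A. H\"oring, {\em A decomposition theorem for projective manifolds with nef anticanonical bundle}, J. Algebraic Geom. 28 (2019).

\bibitem[CGH]{CGH} X. Chen, J. Ge, F. Han, {\em Almost nonnegative Ricci curvature and new vanishing theorems for genera}, arXiv:2209.11951.

\bibitem[Che00]{Che00} X. X. Chen, {\em The space of K\"ahler metrics}, J. Differential Geom. 56 (2000).

\bibitem[Dar15]{Dar15} T. Darvas, {\em The Mabuchi geometry of finite energy classes}, Adv. Math. 285 (2015).

\bibitem[Dem92]{Dem92} J.-P. Demailly, {\em Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).

\bibitem[DPS93]{DPS93} J.-P. Demailly, Th. Peternell, M. Schneider, {\em K\"ahler manifolds with numerically effective Ricci class}, Compositio Math. 89 (1993).

\bibitem[DPS01]{DPS01} J.-P. Demailly, Th. Peternell, M. Schneider, {\em Pseudo-effective line bundles on compact K\"ahler manifolds}, Internat. J. Math. 12 (2001).

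\bibitem[Eno88]{Eno88} I. Enoki, {\em Stability and negativity for tangent sheaves of minimal K\"ahler spaces}, Lecture Notes in Math. 1339, Springer, 1988.

\bibitem[Gal88]{Gal88} S. Gallot, {\em In\'egalit\'es isop\'erim\'etriques et analytiques sur les vari\'et\'es riemanniennes}, Ast\'erisque 163--164 (1988).

\bibitem[GHS]{GHS} T. Graber, J. Harris, J. Starr, {\em Families of rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).

\bibitem[Gro96]{Gro96} M. Gromov, {\em Positive curvature, macroscopic dimension, spectral gaps and higher signatures}, Progr. Math. 132, Birkh\"auser, 1996.

\bibitem[KMM92]{KMM92} J. Koll\'ar, Y. Miyaoka, S. Mori, {\em Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem[MWWZ]{MWWZ} S. Matsumura, J. Wang, X. Wu, Q. Zhang, {\em Compact K\"ahler manifolds with nef anti-canonical bundle}, preprint, 2025.

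\bibitem[Nak04]{Nak04} N. Nakayama, {\em Zariski-decomposition and abundance}, MSJ Memoirs 14, 2004.

\bibitem[NC]{NC} {\em Holomorphic functions, limits and deformation finiteness for noncollapsed K\"ahler manifolds}, arXiv:2612.26793.

\bibitem[OAI]{OAI} OpenAI, {\em Log abundance in characteristic zero}, preprint, 2026, github.com/openai/math.

\bibitem[SY93]{SY93} J.-P. Sha, D. Yang, {\em Positive Ricci curvature on compact simply connected $4$-manifolds}, Proc. Sympos. Pure Math. 54, Part 3 (1993).

\bibitem[Zha05]{Zha05} Q. Zhang, {\em On projective varieties with nef anticanonical divisors}, Math. Ann. 332 (2005).

\bibitem[Zha06]{Zha06} Q. Zhang, {\em Rational connectedness of log $\bQ$-Fano varieties}, J. Reine Angew. Math. 590 (2006).

\bibitem[Zha07]{Zha07} Y. Zhang, {\em K\"ahler manifolds with almost non-negative Ricci curvature}, Chinese Ann. Math. Ser. B 28 (2007).

\end{thebibliography}

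\end{document}
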